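\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\CC}{\mathbb C}
\nc{\RR}{\mathbb R}
\nc{\ZZ}{\mathbb Z}
\nc{\GG}{\mathbb G}
\nc{\kb}{\overline k}
\nc{\I}{\mathcal I}
\nc{\V}{\mathcal V}
\nc{\Y}{\mathcal Y}
\nc{\cL}{\mathcal L}
\nc{\cH}{\mathcal H}
\nc{\cP}{\mathcal P}
\nc{\cQ}{\mathcal Q}
\nc{\B}{\mathfrak B}
\nc{\one}{\mathbf 1}
\nc{\IC}{\on{IC}}
\nc{\Fr}{\on{Fr}}
\nc{\tr}{\on{tr}}
\nc{\ev}{\on{ev}}
\nc{\Gr}{\on{Gr}}
\nc{\Hom}{\on{Hom}}
\nc{\Aut}{\on{Aut}}

\begin{document}

\title{A Lindel\"of bound for multiple Dirichlet series over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

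\ssec{}

Several basic Dirichlet series have a meromorphic continuation and functional equations, but no Euler product. Among them are the double Dirichlet series of quadratic twists of an $L$-function, Kubota's series of Gauss sums, and Shintani's zeta functions. The Lindel\"of problem asks whether they are as small on the critical line as $L$-functions are expected to be.

For an $L$-function over a function field, the Lindel\"of bound follows from the Riemann hypothesis. No Riemann hypothesis is available for the series just listed, and for them the problem has been open over function fields as well.

We prove that over a function field with a large constant field $\mathbb F_q$, all these series are bounded on the critical line by $Q^{c/\log q}$. Here $Q$ is the conductor, and $c$ depends only on the type of the series. Thus, for every $\epsilon>0$, the bound $Q^\epsilon$ holds once $q$ is large in terms of $\epsilon$, uniformly in the curve and in the twist. There are two limitations. The twist must be tamely ramified, and we do not obtain $Q^{o(1)}$ for a fixed $q$.

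\ssec{Quadratic twists}

Let $\pi$ be a cuspidal representation of $GL(t)$, $t\leq 3$, and consider
$$Z(s,w)=\sum_d L(s,\pi\otimes\chi_d)\,|d|^{-w},$$
with suitable correction factors when $d$ is not squarefree. Hoffstein and Kontorovich \cite{HK} conjectured that this series satisfies a Lindel\"of bound in terms of the conductor of $\pi$. Their motivation was the size of the first non-vanishing quadratic twist.

For $t=1$, subconvex bounds were proved by Blomer \cite{Bl} in the archimedean aspect and by Dahl \cite{Da} in the conductor aspect. Corollary \ref{quadratic} establishes the function field form of the conjecture, in the sense explained above, for all $t\leq 3$.

\ssec{Gauss sums}

Kubota's series is $\sum_f g(P,f)|f|^{-s}$, where $g(P,f)$ is a Gauss sum of order $e$ modulo $f$. Its growth in $P$ controls the error terms for moments of $L$-functions of order $e$ characters, cf. \cite{DFL1}. On the critical line the convexity bound is $|P|^{1/4+\epsilon}$. David, Florea and Lal\'\i n \cite{DFL2} obtained bounds of Lindel\"of type on average over $P$. Corollary \ref{kubota} gives $|P|^{c/\log q}$ for each individual $P$ and every $e$.

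\ssec{Shintani zeta functions}

These series count rings of rank $3$, $4$ or $5$, together with resolvents, by discriminant. For binary cubic forms over $\mathbb Q$, a subconvex bound was proved by Hough and Lee \cite{HL}. Over a curve $X$ of genus $g$ the conductor is a power of $q^g$. Corollary \ref{shintani} bounds all three series on the critical line by $C^{4g+2}$, with $C$ an absolute constant. It follows that such rings can be counted with a square root error term, uniformly in $X$.

\ssec{Nichols algebras}

These results are cases of one theorem. Following work of Diaconu and Pa\c sol \cite{DP}, Sawin \cite{Sa1} realized the coefficients of multiple Dirichlet series over $\mathbb F_q(t)$ as traces of Frobenius on intersection cohomology sheaves of symmetric powers of the line. Hase-Liu \cite{Ha} and Sawin--Whitehead \cite{SW} proved functional equations for Sawin's series. Chang \cite{Ch} found a similar realization for counts of cubic and quartic rings.

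By Kapranov and Schechtman \cite{KS2}, sheaves of this kind correspond to Nichols algebras. We attach a series to such a system of sheaves on an arbitrary curve. Theorem \ref{main} says that the bound holds whenever the Nichols algebra is {\it finite-dimensional}.

\ssec{Changing one Euler factor}

Estimates with an exponent that improves as $q$ grows usually combine a vanishing theorem with a bound on Betti numbers, cf. \cite{ETW}, \cite{Sa2}, \cite{Ma}. Such an argument bounds the coefficients of a series, so it stops at the first pole. Our series may have poles to the right of the critical line.

We remove the poles by changing the Euler factor at one point of the curve: there we replace the intermediate extension by the $*$-extension. The new series converges on the critical line, but it is larger, because the $*$-extension has higher weights.

There are finitely many ways to make this change, and they yield a square system of linear equations in which the original series is one of the unknowns. The main step is to show that the terms of highest weight in this system form a permutation matrix. Solving the system therefore recovers exactly the powers of $q$ that were lost. No functional equation is used.

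\ssec{Notation}

Throughout, $k=\mathbb F_q$ has characteristic $p$, and $\Gamma$ is a finite group of order prime to $p$. We let $X$ be a smooth projective geometrically connected curve over $k$, of genus $g$ and with function field $F$. We fix a finite closed subset $S\subset X$, possibly empty, with $|S|$ geometric points, and put
$$U=X-S,\qquad h=2g+|S|,\qquad Q=q^{h+1}.$$
The $n$-th symmetric power of $Y$ is denoted by $Y^{(n)}$.

We fix $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\CC$, which is used to define weights. Sheaves over finite fields are Weil sheaves, and direct images are derived. Most of our complexes carry a grading by $\ZZ^r$. For such a complex, $\tr$ denotes the alternating trace, in which the part of degree $\theta$ is multiplied by $T^\theta=T_1^{\theta_1}\cdots T_r^{\theta_r}$. The Dirichlet variables are given by $T_i=q^{1/2-s_i}$, so the critical line is the torus $|T_1|=\dots=|T_r|=1$.

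\section{Hurwitz sheaves}

\ssec{}

Let $\I$ be the stack of $\Gamma$-torsors on $\GG_m$. It is proper and \'etale over $k$. After choosing a generator of the tame fundamental group, $\I_{\kb}$ is the quotient of $\Gamma$ by conjugation. For a field $K\supset k$, restriction identifies $\I(K)$ with the groupoid of torsors over $K((z))$, and also with that of torsors over $K((z^{-1}))$.

Replacing $\GG_m$ by the punctured tangent lines of $X$, we obtain a stack $\I_X\to X$. A torsor $E$ on a punctured neighborhood of a point $y$ determines a point $E_y=\ev_y(E)$ of the fiber of $\I_X$ at $y$. We choose a uniformizer at every closed point $y$, and so identify this fiber with $\I_{k(y)}$.

\ssec{} \label{YD}

Local systems on $\I_{\kb}$ form the semisimple category $\Y$ of Yetter--Drinfeld modules, i.e., of $\Gamma$-equivariant $\Gamma$-graded vector spaces $\lambda=\oplus_\gamma\lambda_\gamma$. We write $\dim\lambda$ for the total dimension. The unit object $\one$ is the constant sheaf on the unramified component. The squares of the dimensions of the simple objects add up to $|\Gamma|^2$.

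For a finite extension $K$ of $k$, let $\Lambda_K$ be the set of simple objects whose class is fixed by $\Fr_K$. We place each of them in degree $0\in\ZZ^r$ and give it a Weil structure of weight $0$, the trivial one for $\one$. By Schur orthogonality, the trace functions $\tr\lambda$, $\lambda\in\Lambda_K$, are an orthonormal basis of the functions on $\I(K)$ for the measure $1/|\Aut|$. The total mass of this measure is at most $|\Gamma|$.

\ssec{}

Our datum is a non-zero local system
$$\V=\V_1\oplus\dots\oplus\V_r$$
on $\I_U$, pure of weight $0$ and tamely ramified along $S$. The summand $\V_i$ is placed in the degree given by the $i$-th basis vector of $\ZZ^r$. Up to isomorphism, the geometric fiber of $\V$ at a point of $U$ is an object $V\in\Y$ independent of the point.

The braid group acts on $V^{\otimes n}$ by means of $v\otimes v'\mapsto\gamma v'\otimes v$, for $v\in V_\gamma$. Let $\B_n\subset V^{\otimes n}$ be the image of $\sum_{w\in S_n}\on{sgn}(w)\widetilde w$, where $\widetilde w$ is the positive braid lifting $w$. Then $\B=\oplus_n\B_n$ is the Nichols algebra of $V$ with its braiding multiplied by $-1$. Its coproduct $\B_{a+c}\to\B_a\otimes\B_c$ is induced by the identity of $V^{\otimes(a+c)}$.

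{\it We assume that $\B$ is finite-dimensional.} Let $N$ be its top degree, and put
$$b=\dim\B\geq 2,\qquad C=b\,|\Gamma|.$$
We will use Poincar\'e duality for $\B$, cf. \cite{AG}: the space $\B_N$ is a line, and for every $a\leq N$ the coproduct of its generator is a non-degenerate tensor in $\B_a\otimes\B_{N-a}$.

\ssec{} \label{global}

Let $\Sigma\supset S$ be a finite closed subset of $X$. For each $v\in\Sigma$, let $\lambda_v$ be a local system on $\I_{k(v)}$, pure of weight $0$.

Consider the Hurwitz stack of pairs $(D,E)$, where $D\subset X-\Sigma$ is a reduced divisor of degree $n$ and $E$ is a $\Gamma$-torsor on $X-\Sigma-D$. It is proper and \'etale over the space of such $D$. It carries the local system with fibers
$$\bigotimes_{v\in\Sigma}(\lambda_v)_{E_v}\otimes\bigotimes_{y\in D}\V_{E_y},$$
where both products run over geometric points. Let $\cL^X_n$ be the direct image of this local system to the space of divisors. We denote by $\IC_n$ the intermediate extension of $\cL_n^X[n](\frac n2)$ to $(X-\Sigma)^{(n)}$. It is pure of weight $0$.

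\ssec{}

Take $\Sigma=S$, and let $\Psi=\prod_v\tr\lambda_v$. This is a function of a collection of torsors over the local fields $F_v$, $v\in S$. We set
$$Z(T)=\sum_{n\geq0}(-1)^n\sum_{D\in U^{(n)}(k)}\tr(\Fr_k,(\IC_n)_D)\in\CC[[T_1,\dots,T_r]].$$
The functions $\Psi$ with $\lambda_v\in\Lambda_{k(v)}$ form a basis, and we define $Z(T)$ for an arbitrary function $\Psi$ by linearity. Proposition \ref{euler} below gives a formula valid for all $\Psi$.

We can now formulate our result.

\begin{thm} \label{main}
Suppose that $q\geq 4C^2$ and $|\Psi|\leq1$. Then $Z(T)$ continues meromorphically to a neighborhood of the closed unit polydisc. It is holomorphic along the torus $|T_1|=\dots=|T_r|=1$, and there
$$|Z(T)|\leq C^{2h+2}=Q^{2\log C/\log q}.$$
\end{thm}

\section{The local model}

In this section we describe the sheaves $\IC_n$ near an arbitrary divisor in terms of the affine line.

\ssec{}

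Let $K$ be a finite extension of $k$, and let $V$ be the fiber of $\V$ at a $K$-point of $U$, with its Weil structure. Using the coordinate $z$, we regard $V$ as a translation invariant local system on $\I_{\mathbb A^1}$.

Put $A_n=(\mathbb A^1)^{(n)}$, and let $A_n^\circ$ be the locus of reduced divisors contained in $\GG_m$. Let $\cH_n\to A_n^\circ$ be the stack of pairs $(D,E)$, where $E$ is a torsor on $\GG_m-D$. It has two maps $\ev_0,\ev_\infty$ to $\I$.

Given a local system $\lambda$ on $\I_K$, consider the local system on $\cH_n$ with fibers $\lambda_{E_0}\otimes\bigotimes_{y\in D}V_{E_y}$. We denote by $\cL_n(\lambda)$ its direct image to $A_n^\circ\times\I$, where the map to $\I$ is $\ev_\infty$. We define two perverse sheaves on $A_n\times\I$:
$$L_n(\lambda)=j_{!*}\,\cL_n(\lambda)[n](\tfrac n2),\qquad \nabla_n(\lambda)=u_*u^*L_n(\lambda).$$
Here $j$ is the embedding of $A_n^\circ$, and $u$ is the affine open embedding of $\GG_m^{(n)}$. Thus $L_0(\lambda)=\nabla_0(\lambda)=\lambda$. For $\lambda=\one$ the point $0$ plays no role, and $L_n(\one)$ is the analogue of $\IC_n$ for the affine line.

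These are versions, for an arbitrary group $\Gamma$, of the irreducible and costandard factorizable sheaves of \cite{BFS}.

\ssec{Factorization}

We return to Sect.~\ref{global}, and put $\lambda_y=\one$ for $y\notin\Sigma$. Let $D=\sum m_y\cdot y$ be a geometric point of $X^{(n)}$. The uniformizers identify the strict henselization of $X^{(n)}$ at $D$ with that of $\prod_y A_{m_y}$ at the origin. Let $\cH_D$ be the finite groupoid of torsors on $X_{\kb}-\Sigma-D$.

At a point $y\in U$ we form the local model using the fiber of $\V$ at $y$. At $y\in S$ we use instead the tame local system on $\I_{\GG_m}$ whose germ at $0$ is the germ of $\V$ at $y$.

\begin{prop} \label{factor}
Over the intersection of this henselization with $\prod_yA^\circ_{m_y}$ there is a canonical isomorphism
$$\cL_n^X\simeq H^0\Bigl(\cH_D,\ \underset{y\in\Sigma\cup D}\boxtimes\,\ev_y^*\cL_{m_y}(\lambda_y)\Bigr).$$
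In particular, it is compatible with the Galois action.
\end{prop}

\begin{proof}

This is the usual patching of tame covers. Order the $n$ moving points, and let $B$ be the strict henselization of $X^n$ at a point above $D$. Let $\widetilde B\to B$ be the Fulton--MacPherson blow-up, which separates the moving points from one another and from the points of $\Sigma\cup D$. Its boundary has normal crossings, and it carries a family of pointed nodal curves. Over the closed fiber $\widetilde B_0$, this family is obtained from $X$ by attaching a tree of rational curves at each $y\in D$. The tree carries the marked point $y$ and $m_y$ moving points.

The Hurwitz stack extends to a proper Kummer \'etale stack over $\widetilde B$, which classifies Kummer \'etale torsors on the fibers of this family, cf. \cite{ACV}, \cite{Ol}. Since $\widetilde B$ is proper over a henselian scheme, such a stack and the local systems on it are determined by their restrictions to the log scheme $\widetilde B_0$, cf. \cite{Il}.

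Over $\widetilde B_0$, a torsor consists of an object of $\cH_D$, a torsor on each tree, and identifications at the nodes where the trees are attached. The same description applies to $\cH_{m_y}$, with the same tree. In that case the main component is $\GG_m$, and the torsor on it is $\ev_\infty$. Hence the Hurwitz stack is the fiber product
$$\cH_D\underset{\prod_y\I}\times\prod_y\cH_{m_y},$$
compatibly with evaluation at all marked and moving points. The formula follows by taking direct images. The construction commutes with reordering, so it descends to unordered divisors.

\end{proof}

By the K\"unneth formula, the isomorphism persists after taking intermediate extensions along the diagonals, and $!$- or $*$-extensions along the divisors where a moving point meets $\Sigma$. It also applies to the local model itself. There $X=\mathbb P^1$, and the cohomology of $\cH_D$ is taken relative to $\ev_\infty$.

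\ssec{Passage to complex numbers} \label{complex}

Let $W$ be the ring of Witt vectors of $\kb$, and choose an embedding $W\subset\CC$. Lift $X$ and the geometric points of $\Sigma$ to $W$. Being tame, $\V$ lifts as well, cf. \cite[Exp.~XIII]{SGA1}. Hence $\cL_n^X$ is defined over $W$.

Stratify $X^n$ by coincidences of the points with one another and with $\Sigma$. Each stratum has a Fulton--MacPherson compactification over $W$, whose boundary is a relative normal crossing divisor. Our local systems are tame along this boundary. Consequently, their direct images commute with base change, and have tame lisse cohomology sheaves on all strata.

As in \cite[Sect.~6.1]{BBD}, it follows that the perverse sheaves obtained from tame local systems by $!$-extensions, $*$-extensions, kernels and images exist over $W$. They are locally acyclic over $W$, and these operations commute with restriction to both geometric fibers. Taking $S_n$-invariants of direct images, we get the same statements on $X^{(n)}$ and on $A_n$. We may therefore compute their supports, geometric stalks and cohomology over $\CC$, in the classical topology.

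\section{Relation of the local model with $Z(T)$}

\ssec{}

Let $y$ be a closed point of $U$. Let $\cP=(\cP_m)$ be one of the families $L(\lambda)$, $\nabla(\lambda)$ in the local model at $y$. For $E\in\I(k(y))$ we define the Euler factor
$$e_y(\cP;E)=\sum_{m\geq0}(-1)^m\tr\bigl(\Fr_{k(y)},(\cP_m)_{(0,E)}\bigr),$$
in which each $T_i$ is replaced by $T_i^{\deg y}$. The constant term of $e_y(L(\one);E)$ is $1$ if $E$ is unramified, and $0$ otherwise.

\begin{prop} \label{euler}
We have
$$Z(T)=\sum_E\frac{\Psi(E)}{|\Aut E|}\prod_{y\in U}e_y(L(\one);E_y),$$
where $E$ runs over the $\Gamma$-torsors on $\on{Spec}F$.
\end{prop}

\begin{proof}

We may assume that $\Psi=\prod\tr\lambda_v$. Let $D\in U^{(n)}(k)$. By Proposition \ref{factor}, the stalk of $\IC_n[-n]$ at $D$ is the cohomology of $\cH_D$ with coefficients in the tensor product of the stalks of the $L_{m_y}(\lambda_y)[-m_y]$ at the origin. The trace of Frobenius on it is a sum over $\cH_D(k)$, with weights $1/|\Aut E|$. Frobenius permutes cyclically the tensor factors lying over a closed point $y$, so they contribute the trace of $\Fr_{k(y)}$ on one factor. It remains to sum over $D$.

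\end{proof}

\ssec{}

Fix a closed point $x\in U$, with residue field $K$ of degree $d$ over $k$. Assume for now that $\Psi=\prod\tr\lambda_v$ with $\lambda_v\in\Lambda_{k(v)}$. For $\lambda\in\Lambda_K$, let
$$Z_\lambda(T)\quad\text{and}\quad Z_\lambda^\nabla(T)$$
be the series obtained from Proposition \ref{euler} by replacing the factor at $x$ with $e_x(L(\lambda);E_x)$ and $e_x(\nabla(\lambda);E_x)$, respectively. Thus $Z=Z_\one$.

Take $\Sigma=S\cup x$ and $\lambda_x=\lambda$ in Sect.~\ref{global}. Extend the resulting sheaf $\IC_n$ by zero to $(X-x)^{(n)}$, and then take its $*$-extension to $X^{(n)}$. We denote the result by $\nabla_n^X(\lambda)$.

\begin{lem} \label{trace}
We have
$$Z_\lambda^\nabla(T)=\sum_n(-1)^n\tr\bigl(\Fr_k,H^\bullet(X^{(n)}_{\kb},\nabla_n^X(\lambda))\bigr).$$
If all the $\nabla_m(\lambda)$ have weights $\leq\kappa$, then $\nabla_n^X(\lambda)$ has weights $\leq d\kappa$.
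\end{lem}

\begin{proof}

By Proposition \ref{factor}, the stalk at a divisor meeting $S$ is zero. The other stalks are as in the proof of Proposition \ref{euler}, with a factor $\nabla_{m_y}(\lambda)$ at each of the $d$ geometric points $y$ above $x$. The first assertion now follows from the trace formula. The second holds because an upper bound on weights is a condition on stalks, and the remaining factors have weights $\leq0$.

\end{proof}

\section{The weights of $\nabla(\lambda)$: Statements}

\ssec{}

Let $\lambda\in\Lambda_K$, and let $\Gr_i\nabla_m(\lambda)$ be the graded piece of weight $i$ of the weight filtration. A pure perverse sheaf is canonically a direct sum over strict supports, cf. \cite[Sect.~5.3]{BBD}. We denote by $\lambda^{i,m}$ the summand of $\Gr_i\nabla_m(\lambda)$ supported on $0\times\I$. It is a graded local system on $\I_K$, pure of weight $i$, and it lies in total degree $m$.

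Let $\iota_m:A_{n-m}\to A_n$ be the closed embedding $D\mapsto D+m\cdot0$. The technical core of the paper is the following statement.

\begin{thm} \label{local}
For $\lambda\in\Lambda_K$ the following hold.
\begin{enumerate}
\item In the Grothendieck group of Weil perverse sheaves,
$$[\Gr_i\nabla_n(\lambda)]=\sum_{m\leq n}[\iota_{m*}L_{n-m}(\lambda^{i,m})].$$
\item $\sum_{i,m}\dim\lambda^{i,m}\leq b\dim\lambda$.
\item Let $\kappa(\lambda)$ be the largest $i$ for which some $\lambda^{i,m}$ is non-zero. Then $\oplus_m\lambda^{\kappa(\lambda),m}$ is geometrically simple. If $\lambda^\sharp\in\Lambda_K$ denotes its class, with the grading forgotten, then $\lambda\mapsto\lambda^\sharp$ is a permutation of $\Lambda_K$.
\end{enumerate}
\end{thm}

\noindent{\it Remark.} Point 3 is a geometric counterpart of the fact that a Verma module over the double of a finite-dimensional Nichols algebra has a simple socle, cf. \cite{PV}. We will not need a comparison of the two categories.

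\medskip

We also need a global estimate, which will be proved in Sect.~\ref{cells}. Put
$$R=|\Gamma|^{2g+d}\prod_{v\in S}(\dim\lambda_v)^{\deg v}.$$

\begin{thm} \label{betti}
The group $H^{-i}(X^{(n)}_{\kb},\nabla_n^X(\lambda))$ vanishes unless $i\geq0$ and $n\leq N(h+d+i)$. For $i\geq0$,
$$\sum_n\dim H^{-i}(X^{(n)}_{\kb},\nabla_n^X(\lambda))\leq R\,b^{h+d-1}(b-1)^i.$$
\end{thm}

\ssec{Proof of Theorem \ref{main}}

By Theorem \ref{local} and Lemma \ref{trace}, the sheaf $\nabla_n^X(\lambda)$ has weights $\leq d\kappa(\lambda)$. Since $X^{(n)}$ is proper, its cohomology in degree $-i$ has weights $\leq d\kappa(\lambda)-i$, by \cite{De}.

We have $(b-1)q^{-1/2}<\frac12$. Hence Theorem \ref{betti} shows that $Z^\nabla_\lambda$ converges absolutely when all $|T_j|\leq2^{1/N}$, and that on the closed unit polydisc
\begin{equation} \label{nabla bound}
|K|^{-\kappa(\lambda)/2}\,|Z^\nabla_\lambda(T)|\leq R\,b^{h+d-1}\sum_{i\geq0}2^{-i}\leq R\,b^{h+d}.
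\end{equation}

For any local system $\mu$ on $\I_K$, we have geometrically $L_n(\mu)=\oplus_\nu L_n(\nu)\otimes\Hom(\nu,\mu)$, where $\nu$ runs over the simple objects of $\Y$. Frobenius permutes the summands, so only $\nu\in\Lambda_K$ contribute to traces. Therefore Theorem \ref{local}(1) gives
\begin{equation} \label{system}
Z_\lambda^\nabla=\sum_{\nu\in\Lambda_K}M_{\lambda\nu}Z_\nu,\qquad M_{\lambda\nu}=\sum_{i,m}(-1)^m\tr\bigl(\Fr_K,\Hom(\nu,\lambda^{i,m})\bigr),
\end{equation}
with $T_j$ replaced by $T_j^d$ in the trace. The matrix $M$ has polynomial entries, and $M(0)$ is the identity. This proves the meromorphic continuation.

Let $T$ lie on the unit torus, and divide the row $\lambda$ of $M$ by $|K|^{\kappa(\lambda)/2}$. By Theorem \ref{local}(3), the terms with $i=\kappa(\lambda)$ contribute a single entry, of absolute value $1$, in the column $\lambda^\sharp$. By Theorem \ref{local}(2), the absolute values of all the other terms in this row add up to at most
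$$b\dim\lambda\cdot|K|^{-1/2}\leq Cq^{-1/2}\leq\tfrac12.$$
Since $\lambda\mapsto\lambda^\sharp$ is a permutation, the rescaled matrix is the sum of an isometry for the maximum norm and an operator of norm $\leq\frac12$. So it is invertible, and its inverse has norm $\leq2$. By \eqref{nabla bound} and \eqref{system}, $Z=Z_\one$ is holomorphic at $T$, and
$$|Z(T)|\leq2R\,b^{h+d}.$$

Now let $\Psi$ be any function with $|\Psi|\leq1$, and expand it in the orthonormal basis of Sect.~\ref{YD}. Its $L^2$-norm is at most $|\Gamma|^{|S|/2}$, and
$$\sum_{\lambda_v}(\dim\lambda_v)^{2\deg v}\leq|\Gamma|^{2\deg v}.$$
By the Cauchy--Schwarz inequality,
$$|Z(T)|\leq2\,|\Gamma|^{|S|/2}\,C^{h+d}.$$

It remains to choose $x$. By Weil's estimate, $U$ has a point over $\mathbb F_{q^a}$ as soon as $q^{a/2}\geq h+1$. We can thus arrange that $d\leq1+2\log_q(h+1)$, and then $C^d\leq C(h+1)$. Finally, $(h+1)|\Gamma|^{|S|/2}\leq(2|\Gamma|)^h\leq C^h$ and $2C\leq C^2$. This gives the stated bound. \qed

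\medskip

\noindent{\it Remark.} Let $\Gamma=1$, let $S$ be empty, and let $\V$ be constant of rank one. Then $b=2$ and $Z$ is the zeta function of $X$. The matrix $M$ is the scalar $1-|K|^{1/2}T^d$, which cancels the pole at $s=1$.

\section{The weights of $\nabla(\lambda)$: Proofs}

\ssec{Proof of Theorem \ref{local}(1)}

We use purity and factorization to determine the sheaf away from the origin by induction on $n$. An induction of this kind is carried out for Zastava spaces in \cite[Sect.~5]{BFGM}.

By a theorem of Gabber, the weight filtration on $\nabla_n(\lambda)$ is the Jantzen filtration attached to the function $z_1\cdots z_n$, cf. \cite[Sect.~5.1]{BB}. The latter is defined locally and without reference to Frobenius. It does not change when the function is multiplied by a unit, and it commutes with external product with a perverse sheaf.

Let $D=m\cdot0+\sum_{y\neq0}m_y\cdot y$, with $m<n$. By Proposition \ref{factor}, near $D$ the sheaf $\Gr_i\nabla_n(\lambda)$ is the cohomology of $\cH_D$, relative to $\ev_\infty$, with coefficients in
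$$\Gr_i\nabla_m(\lambda)\boxtimes\underset{y\neq0}\boxtimes\,L_{m_y}(\one).$$
All constituents of $L_{m_y}(\one)$ have full support. By induction on $n$, every strict support of $\Gr_i\nabla_n(\lambda)$ passing through $D$ is one of the subvarieties $\iota_a(A_{n-a})$. The only other possible support is the origin, which is $\iota_n(A_0)$.

Now suppose that $D=\iota_m(D')$ with $D'\in A^\circ_{n-m}$. The summand with strict support $\iota_m(A_{n-m})$ is obtained near $D$ by replacing the first factor with $\lambda^{i,m}$. So it is lisse along $A^\circ_{n-m}$, and its stalks, with their Frobenius actions, are those of $L_{n-m}(\lambda^{i,m})$. By Chebotarev's theorem the two local systems have the same semisimplification. Since the intermediate extension is exact on perverse sheaves that are pure of a given weight, point 1 follows.

\ssec{}

Points 2 and 3 are geometric, and by Sect.~\ref{complex} we may prove them over $\CC$. The filtration on $\nabla_n(\lambda)$ is now the Jantzen filtration, which we denote by $W_i$. We regard a sheaf on $A_n\times\I$ as a sheaf on $\CC^{(n)}$ with values in $\Y$. All perverse sheaves in this section are constructible with respect to the stratification by the multiplicity at $0$ and the multiplicities of the other points.

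For such a sheaf $\cP$, consider the cohomology with supports
$$\Phi(\cP)=R\Gamma_{\RR_{\geq0}^{(n)}}(\CC^{(n)},\cP).$$
Functors of this type are used in \cite{BFS} to construct modules over quantum groups.

\begin{lem} \label{exact}
The complexes $\Phi(\cP)$ and $R\Gamma_{\RR^{(n)}}(\CC^{(n)},\cP)$ are concentrated in degree $0$. In particular, $\Phi$ is an exact functor to $\Y$.
\end{lem}

\begin{proof}

Let $\cP'$ be a perverse sheaf on $\CC^n$, constructible with respect to a complexified real central hyperplane arrangement. By \cite[Prop.~2.2]{KS1}, its $!$-restriction to $\RR^n$ is a sheaf in degree $0$. This sheaf is conic, so $R\Gamma_{\RR^n}(\CC^n,\cP')$ is its stalk at the origin.

Consider the quotient map $f:\CC^n\to\CC^{(n)}$ sending $(w_j)$ to $\sum[w_j^2]$. The sheaf $\cP$ is a direct summand of $f_*f^*\cP$. Since $f_*$ is exact for the perverse t-structure, $\cP$ is a direct summand of $f_*\cP'$, where $\cP'={}^pH^0(f^*\cP)$. The sheaf $\cP'$ is constructible for the arrangement of type $B_n$, and $f^{-1}(\RR^{(n)}_{\geq0})=\RR^n$. This proves the assertion about $\Phi$. For the other one, use the map $(w_j)\mapsto\sum[w_j]$.

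\end{proof}

\ssec{}

We recall how $\B$ appears, cf. \cite[Sect.~3.3]{KS2}. Apply $R\Gamma_{\RR^{(n)}}$ to the $!$- and $*$-extensions of $\cL_n(\one)[n]$ from the space of all reduced divisors in $\CC$. Both results are $V^{\otimes n}$, and the map between them is the operator defining $\B_n$. Hence
\begin{equation} \label{KS}
R\Gamma_{\RR^{(n)}}(\CC^{(n)},L_n(\one))=\B_n.
\end{equation}
Restriction to the open set of divisors with $a$ points to the left of a given vertical line and $c$ points to its right is the coproduct $\B_{a+c}\to\B_a\otimes\B_c$. Indeed, for the $*$-extension it is the identity of $V^{\otimes(a+c)}$.

Over divisors contained in the right half-plane we have $L_n(\mu)=\mu\otimes L_n(\one)$, functorially in $\mu$. Since $\nabla_n(\lambda)$ is a $*$-extension, it follows that
\begin{equation} \label{cofree}
\Phi(\nabla_n(\lambda))=R\Gamma_{\RR_{>0}^{(n)}}\bigl((\CC^*)^{(n)},L_n(\lambda)\bigr)=\lambda\otimes\B_n.
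\end{equation}

On a sheaf supported at the origin, $\Phi$ is the stalk. By exactness, $\sum_i\dim\lambda^{i,m}\leq\dim(\lambda\otimes\B_m)$. Summing over $m$, we obtain Theorem \ref{local}(2).

\ssec{}

For $\rho>0$ and $n=a+c$, let $\Omega_{a,c}\subset\CC^{(n)}$ be the open set of divisors with $a$ points in $|z|<\rho$ and $c$ points in $|z|>\rho$. A sheaf $\cP$ on $\CC^{(a)}$ with values in $\Y$ can be written as $\oplus_\mu\cP_\mu\otimes\mu$, with $\mu$ simple. We put $L_c(\cP)=\oplus_\mu\cP_\mu\boxtimes L_c(\mu)$, restricted to $\Omega_{a,c}$.

Cutting torsors along the circle $|z|=\rho$ gives isomorphisms
$$\nabla_n(\lambda)|_{\Omega_{a,c}}\simeq L_c(\nabla_a(\lambda)),\qquad L_n(\mu)|_{\Omega_{a,c}}\simeq L_c(L_a(\mu)).$$
They are associative with respect to cutting along two circles, and the first one respects the Jantzen filtrations.

A family $\cQ=(\cQ_n)$ of quotients of the $\nabla_n(\lambda)$ will be called {\it factorizable} if the first isomorphism identifies $\cQ_n|_{\Omega_{a,c}}$ with $L_c(\cQ_a)$, for all $a$, $c$ and $\rho$. For example, $\nabla(\lambda)/W_i$ is factorizable.

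\begin{prop} \label{top}
If $\cQ$ is a non-zero factorizable quotient of $\nabla(\lambda)$, then $\Phi(\cQ_N)\neq0$.
\end{prop}

\begin{proof}

Let $a$ be minimal with $\cQ_a\neq0$. Every divisor of degree $a$ other than $a\cdot0$ lies in some $\Omega_{a',c}$ with $a'<a$. Hence $\cQ_a$ is supported at the origin, and $\Phi(\cQ_a)\neq0$. By Lemma \ref{exact} and \eqref{cofree}, $\Phi(\cQ_a)$ is a quotient of $\lambda\otimes\B_a$. In particular, $a\leq N$.

Restriction to $\Omega_{a,N-a}$ gives a commutative diagram
$$
\CD
\lambda\otimes\B_N @>>> \lambda\otimes\B_a\otimes\B_{N-a}\\
@VVV @VVV\\
\Phi(\cQ_N) @>>> \Phi(\cQ_a)\otimes\B_{N-a},
\endCD
$$
whose upper arrow is the coproduct. By Poincar\'e duality, the coproduct of a generator $\beta\in\B_N$ is $\sum_j\beta_j\otimes\beta^j$, where $(\beta_j)$ and $(\beta^j)$ are bases of $\B_a$ and $\B_{N-a}$. So for $l\in\lambda$, the image of $l\otimes\beta$ in the lower right corner is
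$$\sum_j[l\otimes\beta_j]\otimes\beta^j.$$
The classes $[l\otimes\beta_j]$ span $\Phi(\cQ_a)$, so this image is non-zero for some $l$. Therefore $\Phi(\cQ_N)\neq0$.

\end{proof}

\ssec{Proof of Theorem \ref{local}(3)}

Since $\B_N$ is an invertible object, $\Phi(\nabla_N(\lambda))=\lambda\otimes\B_N$ is simple. So there is exactly one $\kappa$ with $\Phi(\Gr_\kappa\nabla_N(\lambda))\neq0$. Proposition \ref{top} shows that $\nabla(\lambda)/W_\kappa=0$. Thus $\kappa=\kappa(\lambda)$, and $\Gr_\kappa\nabla(\lambda)$ is a factorizable quotient.

Consider the summand of $\Gr_\kappa\nabla_n(\lambda)$ with strict support $\iota_m(A_{n-m})$. On the open stratum of this support, cutting along a small circle identifies it with $L_{n-m}(\lambda^{\kappa,m})$. Taking intermediate extensions, we get
$$\Gr_\kappa\nabla_n(\lambda)\simeq\bigoplus_m\iota_{m*}L_{n-m}(\lambda^{\kappa,m}).$$
These isomorphisms commute with cutting along any circle. Indeed, it suffices to check this on the open strata, where it is the associativity noted above.

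Decompose each $\lambda^{\kappa,m}$ into simple objects. Every summand $\mu$ then gives a non-zero factorizable quotient $(\iota_{m*}L_{n-m}(\mu))_n$ of $\nabla(\lambda)$. By Proposition \ref{top}, each of them contributes a non-zero direct summand to the simple object $\lambda\otimes\B_N$. So there is only one such $\mu$. Its class $\lambda^\sharp$ lies in $\Lambda_K$, because the weight filtration is defined over $K$.

Finally, $\Phi(L_{n-m}(\lambda^\sharp))$ equals $\lambda\otimes\B_N$ for $n=N$, and it vanishes for $n>N$ by \eqref{cofree}. In other words, $\lambda\otimes\B_N$ is the last non-zero term of the sequence $\Phi(L_j(\lambda^\sharp))$, $j\geq0$. Hence $\lambda^\sharp$ determines $\lambda$. An injective map of the finite set $\Lambda_K$ to itself is a permutation, and Theorem \ref{local} is proved.

\section{Cohomology of symmetric powers} \label{cells}

In this section we prove Theorem \ref{betti}, again working over $\CC$.

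\ssec{}

Let $\cP_n$ be the Verdier dual of the restriction of $\nabla_n^X(\lambda)$ to $(X-x)^{(n)}$. It is built from the dual local systems, and it is a $*$-extension along $S$. The group in the theorem is dual to
$$H_c^i((X-x)^{(n)},\cP_n).$$

Choose a cell decomposition of the surface $X$ with one face, whose vertices are the $d$ points above $x$ and whose edges avoid $S$. It has $2g+d-1$ edges. For each point of $S$, add a loop that starts at a vertex and encloses this point alone. Then $X-x$ is the disjoint union of
$$h+d-1\text{ open edges},\qquad|S|\text{ discs centered at points of }S,\qquad\text{one further disc}.$$

Stratify $(X-x)^{(n)}$ by the number of points in each of these cells. A stratum is a product of symmetric powers of cells. Its compactly supported cohomology does not change if the cells are slightly shrunk, after which they lie in disjoint discs.

A torsor on the complement of these discs and of $x$ is determined by its boundary monodromies and by $2g$ further elements of $\Gamma$. These are subject to one relation and are taken up to conjugation. Hence, on a stratum, $\cP_n$ is a direct summand of
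$$\CC[\Gamma^{2g}]\otimes(\lambda^*)^{\otimes d}\otimes\underset{\text{cells}}\boxtimes\,(\text{the local model on the cell}),$$
where objects of $\Y$ are replaced by their underlying vector spaces. The first two factors have dimension at most $|\Gamma|^{2g+d}$. We treat the three kinds of cells in turn.

\ssec{The edges}

By \eqref{KS} and duality, an edge with $m$ points contributes $\B_m^*$ in degree $0$. This vanishes for $m>N$, and its dimensions for all $m$ add up to $b$.

\ssec{The discs centered at $S$}

Identify such a disc with $\CC$, so that its center is $0$. The complex on $\CC^{(m)}$ is conic, so its compactly supported cohomology is its costalk at the origin. For $m>0$ this costalk is zero, since the complex is a $*$-extension from $(\CC^*)^{(m)}$. For $m=0$ we get $\lambda_v^*$ in degree $0$.

\ssec{The remaining disc}

Here we use the Fox--Neuwirth stratification, as in \cite{ETW} and \cite{KS2}. Identify the disc with $\CC$, and group the points of a divisor by their imaginary parts. The divisors that occupy $i$ horizontal lines, with $m_1,\dots,m_i\geq1$ points on them, form a stratum
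$$\RR^i\times\RR^{(m_1)}\times\dots\times\RR^{(m_i)}.$$
Our complex is constant along $\RR^i$, and it is an external product along the other factors. So this stratum contributes $\B_{m_1}^*\otimes\dots\otimes\B_{m_i}^*$ in degree $i$. Thus the contributions in degree $i$ involve at most $Ni$ points, and their dimensions add up to $(b-1)^i$.

\medskip

Multiplying the contributions of all the cells, we obtain the total dimension $R\,b^{h+d-1}(b-1)^i$ in degree $i\geq0$, and nothing in negative degrees. At most $N(h+d-1+i)$ points are involved in degree $i$. Theorem \ref{betti} follows from the spectral sequence of the stratification.

\section{The classical series}

We now specialize Theorem \ref{main} to the series of the Introduction.

\ssec{Quadratic twists}

Let $p$ be odd and $\Gamma=\{\pm1\}$. Let $\rho$ be a tame local system on $U$ of rank $t\leq3$, pure of weight $0$. The stack $\I_U$ has a ramified and an unramified component. We take for $\V_1$ the tensor product of $\rho$ with the sign character on the unramified component, and for $\V_2$ the constant sheaf on the ramified one. Write $T_1=q^{1/2-s}$ and $T_2=q^{1/2-w}$.

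In degree $(m,0)$ the stalk of $L_m(\one)$ at the origin is the $m$-th symmetric power of $\rho_y\otimes\on{sgn}$. In degree $(m,1)$ with $m>0$ the stalk of $L_{m+1}(\one)$ is zero, since each of the $m$ points has monodromy $-1$ around the last one. So the terms of Proposition \ref{euler} that are squarefree in the second variable add up to
$$\frac12\sum_E\Psi(E)\,L_U(s,\rho\otimes\chi_E)\,|d_E|^{-w},$$
where $d_E$ is the part of the discriminant prime to $S$. The other terms are the correction factors, defined as in \cite{DP} and \cite{Sa1}. We denote the whole series by $Z(s,w;\rho)$.

The algebra $\B$ is of Cartan type with parameter $-1$. Its diagram is a star with $t$ leaves, that is, $A_2$, $A_3$ or $D_4$. Hence $b=2^3$, $2^6$ or $2^{12}$, cf. \cite{He}, and $C\leq2^{13}$.

\begin{cor} \label{quadratic}
If $q\geq2^{28}$ is odd and $|\Psi|\leq1$, then for $\on{Re}s=\on{Re}w=\frac12$,
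$$|Z(s,w;\rho)|\leq2^{26(2g+|S|+1)}.$$
\end{cor}

\ssec{Sawin's series}

Let $\chi$ be a character of $k^*$ of order $e$, and let $(M_{ij})$ be a symmetric integer matrix of size $r$. Sawin's coefficients $a(f_1,\dots,f_r)$ are defined on tuples of monic polynomials in $k[z]$. They are the traces of the intermediate extension of the Kummer sheaf with trace function
\begin{equation} \label{kummer}
\chi\Bigl(\prod_i\on{Res}(f_i',f_i)^{M_{ii}}\prod_{j<i}\on{Res}(f_j,f_i)^{M_{ji}}\Bigr),
\end{equation}
where $\on{Res}(f,f_i)$ is the product of the values of $f$ at the roots of $f_i$, cf. \cite{Sa1}.

Take $X=\mathbb P^1$ and $\Gamma=\mu_e^r$, and describe torsors by Kummer theory. Let $V_i$ be the rank one local system on the component of $\I$ formed by the classes $(c_1,\dots,c_iz,\dots,c_r)$, with trace function $\chi(\prod_{j\leq i}c_j^{M_{ji}})$. Let $\lambda_\infty$ be the direct image of the constant sheaf from the points $(z^{d_1},\dots,z^{d_r})$, $0\leq d_i<e$. This choice selects the torsors $(f_1,\dots,f_r)$ with all $f_i$ monic, and $\cL_n^X$ becomes the sum of the sheaves \eqref{kummer} of total degree $n$.

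The algebra $\B$ is of diagonal type, with parameters
$$q_{ii}=-\zeta^{M_{ii}},\qquad q_{ij}q_{ji}=\zeta^{M_{ij}},$$
where $\zeta$ is a primitive $e$-th root of unity. The finite-dimensional cases are given by the classification in \cite{He}.

Let $P$ be a squarefree polynomial, and let $S$ consist of its zeros and $\infty$. Dirichlet characters $\psi_1,\dots,\psi_r$ modulo $P$ are tame local systems on $U$. We put $\V_i=V_i\otimes\psi_i$, and $\lambda_v=\one$ at the zeros of $P$. Since $|\tr\lambda_\infty|\leq e^r$, Theorem \ref{main} gives the following.

\begin{cor} \label{sawin}
Suppose that $b<\infty$, and that $q\geq4C^2$ with $C=e^rb$. Then the continuation of
$$\sum_{(f_1\cdots f_r,P)=1}a(f_1,\dots,f_r)\prod_i\psi_i(f_i)\,|f_i|^{-s_i}$$
to $\on{Re}s_1=\dots=\on{Re}s_r=\frac12$ is bounded by $e^rC^{2\deg P+4}$.
\end{cor}

In rank one we obtain Kubota's series. Let $q$ be odd, let $\eta$ be a character of $k^*$ of order $e\geq2$, and let $g(P,f)$ be the Gauss sum modulo $f$ of the residue symbol attached to $\eta$, with additive twist $P$.

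\begin{cor} \label{kubota}
There is a constant $C_e$, depending only on $e$, such that for $q\geq16e^4$, every non-zero polynomial $P$, and $\on{Re}s=1$,
$$\Bigl|\sum_{f\text{ monic},\ (f,P)=1}g(P,f)\,|f|^{-s}\Bigr|\leq C_e^{\,1+\deg P}.$$
The sum is understood by meromorphic continuation.
\end{cor}

\begin{proof}

Let $\xi$ be the quadratic character of $k^*$, and let $g_\eta$ be the Gauss sum of $\eta$. Take $r=1$ and $\chi^{M_{11}}=\xi\eta$, with $\chi$ of order $\on{lcm}(2,e)$. Then $b=e$ and $C\leq2e^2$. By \cite[Sect.~2]{SW}, for $f$ of degree $n$,
$$a(f)=\xi(-1)^{n(n-1)/2}\,g_\eta^{-n}\sum_{u^e\mid f}|u|^{e-1}g(1,f/u^e).$$

Apply Corollary \ref{sawin} to the character $\psi(f)=(P/f)_\eta^{-1}$, for which $\psi(f)g(1,f)=g(P,f)$. Up to a rotation of $T$, this is a Dirichlet character modulo the radical of $P$. The sign above depends only on $n$ modulo $4$, so it can be removed by taking a bounded linear combination of rotations of $T$. The factor $(\sqrt q/g_\eta)^n$ is another rotation. We conclude that
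$$\sum_{(f,P)=1}g(P,f)\,|f|^{-1}T^{\deg f}\cdot\sum_{(u,P)=1}|u|^{-1}T^{e\deg u}$$
satisfies a bound of the required form on $|T|=1$. The inverse of the second factor is
$$(1-T^e)\prod_{\pi\mid P}(1-|\pi|^{-1}T^{e\deg\pi})^{-1},$$
and its absolute value is at most $2^{1+\deg P}$.

\end{proof}

\ssec{Shintani zeta functions}

Let $\delta\in\{3,4,5\}$ and $p>\delta$. Let $(G_\delta,Y_\delta)$ be the prehomogeneous space of binary cubic forms, of pairs of ternary quadratic forms, or of quadruples of alternating forms in five variables. Its discriminant $\Delta$ has degree $\dim Y_\delta=\dim G_\delta$, and the open substack $\{\Delta\neq0\}$ of $Y_\delta/G_\delta$ is $BS_\delta$.

Let $\mathcal R_n$ be the stack of maps $X\to Y_\delta/G_\delta$ whose discriminant is non-zero and has a divisor of degree $n$. The Shintani zeta function of $X$ is
$$\xi_\delta(X,s)=\sum_n|\mathcal R_n(k)|\,q^{-ns},$$
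where points are counted with weights $1/|\Aut|$.

We use the following results of Chang \cite{Ch}, valid for curves over any base on which $\delta!$ is invertible. The stack $\mathcal R_n$ is a smooth Deligne--Mumford stack of relative dimension $n$. The discriminant map $\on{br}:\mathcal R_n\to X^{(n)}$ is proper. Over the reduced divisors, $\mathcal R_n$ is the stack of simply branched covers of degree $\delta$.

Take $\Gamma=S_\delta$ and $S=\emptyset$, and let $\V$ be the constant sheaf on the component of transpositions in $\I_X$. The next proposition is proved in \cite{Ch} for $\delta=3,4$ by means of Igusa zeta functions, and for $\delta=5$ under a conjecture on such a function. We replace that conjecture by the known $b$-function.

\begin{prop}
We have $\on{br}_*\overline{\mathbb Q}_\ell[n](\frac n2)\simeq\IC_n$. Hence $\xi_\delta(X,s)=Z(q^{1/2-s})$.
\end{prop}

\begin{proof}

Lift $X$ to $W$. The left-hand side is locally acyclic over $W$, since $\mathcal R_n$ is smooth and $\on{br}$ is proper. So is the right-hand side, by Sect.~\ref{complex}. The special fiber of each is therefore the nearby cycles complex of its generic fiber, and it suffices to show that $\on{br}$ is small over $\CC$.

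The largest root of the $b$-function of $\Delta$ is $-\frac56$, $-\frac34$ or $-\frac7{10}$, respectively. See the table in \cite{Ki}; the last case is due to Ozeki and Yano. By \cite[Thm.~10.6]{Ko}, the log canonical threshold of $\Delta$ is at least $\frac7{10}$. By \cite{Mu}, the set of arcs $v\in Y_\delta(\CC[[z]])$ along which $\Delta$ has order $m$ then has codimension at least $\frac7{10}m$.

The determinant of the infinitesimal action $\on{Lie}G_\delta\to Y_\delta$ at $v$ is a non-zero relative invariant of degree $\dim Y_\delta$, so it is a constant multiple of $\Delta(v)$. By Hensel's lemma, each orbit of $G_\delta(\CC[[z]])$ in the above set of arcs has codimension $m$. Hence a family of distinct orbits in it has dimension at most $\lfloor\frac3{10}m\rfloor$.

A point of $\on{br}^{-1}(\sum m_y\cdot y)$ is determined, up to finitely many choices, by the orbits of its germs at the points $y$. So this fiber has dimension at most $\sum\lfloor\frac3{10}m_y\rfloor$. The corresponding stratum of $X^{(n)}$ has codimension $\sum(m_y-1)$. Since $2\lfloor\frac3{10}m\rfloor<m-1$ for every $m\geq2$, the map is small.

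\end{proof}

For $\delta=3,4,5$ the algebra $\B$ has dimension $12$, $576$ and $8294400$, cf. \cite{GHV}. Let $C_\delta$ be this dimension multiplied by $\delta!$.

\begin{cor} \label{shintani}
Let $p>\delta$ and $q\geq4C_\delta^2$. For every curve $X$ of genus $g$ over $\mathbb F_q$,
$$|\xi_\delta(X,s)|\leq C_\delta^{\,4g+2}\qquad\text{for }\on{Re}s=\tfrac12.$$
Moreover, for every $n\geq0$,
$$\Bigl|\,|\mathcal R_n(k)|+q^{n/2}\sum_{0<|\tau|<1}\underset{T=\tau}{\on{Res}}\,\frac{Z(T)}{T^{n+1}}\Bigr|\leq C_\delta^{\,4g+2}\,q^{n/2}.$$
\end{cor}

The first assertion is Theorem \ref{main}. The second follows from it by integrating $Z(T)T^{-n-1}$ over the unit circle. The residues are the main terms of the count, coming from the poles of $\xi_\delta(X,s)$ with $\on{Re}s>\frac12$.

\end{document}
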